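\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Algorithm}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\ve}{\varepsilon}
\newcommand{\ox}{\bar x}
\newcommand{\norm}[1]{\|#1\|}

\title{\bf Optimal convergence rates of inexact reduced\\ gradient methods in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract}. This paper determines when, and how fast, the inexact reduced gradient (IRG) methods of Khanh, Mordukhovich, and Tran converge under the Kurdyka-\L ojasiewicz (KL) property. The exact range of radius reduction factors ensuring global convergence is found. Convergence rates are obtained without Lipschitz continuity of the gradient and without manually controlled errors. For $\nu$-H\"older gradients, the sublinear rates are shown to be optimal among all first-order methods, deterministic or randomized, in every fixed dimension $n\ge5+3/\nu$. In particular, the classical KL rates for Lipschitz gradients, and the $O(\delta^{-2})$ complexity of finding a $\delta$-stationary point, cannot be improved already on $\R^8$. A faster method is given for $n<2+2/\nu$, which includes $\R^3$. The dimensions in between are left open.}

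\section{Introduction}\label{sec:intro}

Let $f:\R^n\to\R$ be continuously differentiable (${\cal C}^1$-smooth) and possibly nonconvex. We study the problem
\begin{equation}\label{problem}
{\rm minimize}\quad f(x)\quad\text{over }\;x\in\R^n
\end{equation}
when $\nabla f$ can only be approximated. For this setting, Khanh, Mordukhovich, and Tran \cite{kmt} introduced the {\em inexact reduced gradient} (IRG) methods. These methods keep an error radius and a stationarity radius, and multiply them by factors $\theta$ and $\mu$, respectively, whenever the approximate gradient is small.

The main results of \cite{kmt} (Theorems~5.5 and 5.8 of the arXiv version) state that, with backtracking stepsizes, the iterates converge to any accumulation point $\ox$ at which $f$ has the {\em Kurdyka-\L ojasiewicz} (KL) {\em property}. If the KL exponent $q$ exceeds $1/2$, the distance to $\ox$ is $O(k^{-(1-q)/(2q-1)})$, which is the rate found by Attouch and Bolte \cite{ab} for the proximal method. Both theorems require a vanishing sequence of manually controlled errors and the inequality $\theta<\mu$, although the experiments in \cite{kmt} use $\theta=\mu$. The rate also requires a {\em locally Lipschitz} gradient, and it counts only the iterations that move. Whether it is the best possible rate is not addressed. The closest related results are the following.
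\begin{itemize}
\item Bento et al.\ \cite{bmmn} prove finite termination for $q<1/2$ for a class of descent methods and apply it to the IRG methods. Descent methods for functions with H\"older gradients are analyzed by Yashtini \cite{yashtini} and, under the KL property, by Ahookhosh et al.\ \cite{agkr}.

\item For Lipschitz gradients, gradient descent is optimal for finding $\delta$-stationary points (Carmon et al.\ \cite{cdhs}), for $q=1/2$ (Yue et al.\ \cite{yfl}), and for $q>1/2$ (Masiha et al.\ \cite{mkt}). In these lower bounds {\em the dimension grows with the number of queries}, so they do not restrict the asymptotic rate for a given function on $\R^n$. Hinder and Jiang \cite{hj} obtain asymptotic lower bounds in Hilbert space.

\item The study of {\em fixed} dimensions goes back to Vavasis \cite{vavasis} and Bubeck and Mikulincer \cite{bm}. Hollender and Zampetakis \cite{hz} show that $\Theta(\delta^{-1})$ queries are needed to find a $\delta$-stationary point in the plane. The bound $\Omega(\delta^{-2})$ of Chewi et al.\ \cite{cbs} applies only to deterministic methods that never evaluate $f$. For methods using values and gradients in a fixed dimension $n\ge3$, the bounds collected by Zhou et al.\ \cite{zss} leave the gap between $\delta^{-1}$ and $\delta^{-2}$. A corresponding gap for $q=1/2$ is noted by Ou and Wang \cite{ow}.
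\end{itemize}

Problem \eqref{problem} is posed in a fixed dimension, so the natural question is whether some other method converges faster there. We first remove the extra assumptions from the theorems of \cite{kmt} and then answer this question for all but finitely many $n$. Our main results are as follows.
\begin{itemize}
\item {\em Exact range of parameters.} Without manually controlled errors, the IRG iterates converge for all KL functions if and only if $\theta\le\mu$. For locally Lipschitz gradients and exponent $q$, the exact condition is $\theta<\mu^{2q-1}$ (Theorems~\ref{thm:conv} and \ref{thm:counter}).

\item {\em Rates for all ${\cal C}^1$-smooth KL functions}, counting all iterations (Theorem~\ref{thm:rate}). If $\nabla f$ is $\nu$-H\"older around $\ox$ and $\kappa:=q(1+\nu)-\nu>0$, they read
\begin{equation}\label{rates}
f(x^k)-f(\ox)=O\big(k^{-\nu/\kappa}\big),\qquad\norm{x^k-\ox}=O\big(k^{-(1-q)\nu/\kappa}\big).
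\end{equation}

\item {\em Optimality in fixed dimension.} If $n\ge5+3/\nu$, there is a random function on $\R^n$ on which no first-order method achieves either estimate in \eqref{rates} with $o$ in place of $O$ (Theorem~\ref{thm:lower}). The same construction gives the bound $\Omega(\delta^{-2})$ for stationary points on $\R^8$ (Corollary~\ref{cor:stat}).

\item {\em Failure of optimality in low dimension.} If $n<2+2/\nu$, a randomized method is faster. It finds a $\delta$-stationary point on $\R^3$ with $O(\delta^{-12/7})$ expected queries (Proposition~\ref{prop:low}).
\end{itemize}

The lower bound is the main novelty. Hiding a random descent path is an idea of Aldous \cite{aldous}, a clock coordinate is used for discrete local search by Zhang \cite{zhang}, and smooth hidden paths appear in \cite{vavasis,bm,hz}. To the best of our knowledge, the recursive construction that forces a linear number of queries in a fixed dimension is new.

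Section~\ref{sec:prelim} recalls the IRG scheme. Section~\ref{sec:conv} establishes convergence and rates. Section~\ref{sec:cells} constructs the hard functions, and Section~\ref{sec:opt} derives the optimality results. Section~\ref{sec:conc} lists what remains open.

\section{IRG Methods and Related Properties}\label{sec:prelim}

The norm is Euclidean, and $\B(x,r)$ is the closed ball with center $x$ and radius $r$. The letters $c$ and $C$ denote positive constants that may change from line to line. We use the KL property in the form of Absil et al.\ \cite{ama}.

\begin{Definition}\label{def:kl}
The function $f$ has the {\em KL property} at $\ox$ if there is a nondecreasing function $\psi:(0,\bar s)\to(0,\infty)$, with $1/\psi$ integrable, such that
\[
\norm{\nabla f(x)}\ge\psi\big(f(x)-f(\ox)\big)
\]
for all $x$ near $\ox$ with $0<f(x)-f(\ox)<\bar s$. It has {\em exponent} $q\in(0,1)$ if one can take $\psi(s)=Ms^q$ with $M>0$.
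\end{Definition}

A {\em modulus} of $\nabla f$ on a ball is a concave increasing bijection $\omega$ of $[0,\infty)$ such that $\norm{\nabla f(x)-\nabla f(x')}\le\omega(\norm{x-x'})$ on that ball. By uniform continuity, every ${\cal C}^1$-smooth function has a modulus on every ball. The gradient is {\em $\nu$-H\"older}, $\nu\in(0,1]$, if one can take $\omega(s)=Ls^\nu$.

\begin{Algorithm}[\bf IRG method with backtracking]\label{alg}\quad

\noindent{\bf Step 0}. Fix $x^1\in\R^n$, $\ve_1,r_1>0$, and $\theta,\mu,\beta,\gamma\in(0,1)$. Put $t_0:=1$. For $k=1,2,\ldots$ do the following.

\noindent{\bf Step 1}. Find $g^k$ with $\norm{g^k-\nabla f(x^k)}\le\ve_k$.

\noindent{\bf Step 2} (null iteration). If $\norm{g^k}\le r_k+\ve_k$, put $r_{k+1}:=\mu r_k$, $\ve_{k+1}:=\theta\ve_k$, $d^k:=0$, $t_k:=t_{k-1}$.

\noindent{\bf Step 3}. Otherwise keep both radii and put $d^k:=-(1-\ve_k/\norm{g^k})g^k$. Choose $\bar t_k\in[t_{k-1},1]$, and let $t_k$ be the first of the numbers $t=\bar t_k,\gamma\bar t_k,\gamma^2\bar t_k,\ldots$ such that
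\begin{equation}\label{decrease}
f(x^k+td^k)\le f(x^k)-\beta t\norm{d^k}^2.
\end{equation}

\noindent{\bf Step 4}. Put $x^{k+1}:=x^k+t_kd^k$.
\end{Algorithm}

The method of \cite{kmt} is the case $\bar t_k=1$, with the further requirement that $\norm{g^k-\nabla f(x^k)}\le\rho_k$ for a prescribed sequence $\rho_k\to0$. Write $G_k:=\norm{\nabla f(x^k)}$ and, at non-null iterations, $D_k:=-\langle\nabla f(x^k),d^k\rangle/\norm{d^k}$. The bound $D_k\ge\norm{d^k}$ below is from \cite{kmt}; it shows that the linesearch is finite. The last bound is responsible for the threshold $\mu^{2q-1}$.

\begin{Lemma}\label{lem:dir}
At a null iteration, $G_k\le r_k+2\ve_k$. At a non-null iteration,
\[
r_k<\norm{d^k}\le D_k\le G_k\le\norm{d^k}+2\ve_k\quad\text{and}\quad D_k\ge\tfrac14\min\big\{G_k,\;G_k^2/\ve_k\big\}.
\]
\end{Lemma}
\begin{proof}
We always have $G_k\le\norm{g^k}+\ve_k$. At a non-null iteration, $\norm{g^k}=\norm{d^k}+\ve_k$ and $D_k=\langle\nabla f(x^k),g^k\rangle/\norm{g^k}\ge\norm{g^k}-\ve_k$. This gives all the claims but the last. Expanding $\norm{\nabla f(x^k)-g^k}^2\le\ve_k^2$ yields
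\[
G_k^2\le2\norm{g^k}D_k\le2(D_k+\ve_k)D_k\le4\max\{D_k^2,\ve_kD_k\}.\qedhere
\]
\end{proof}

The next lemma bounds the stepsizes from below. Given a modulus $\omega$, define
\[
\lambda(r):=\min\big\{1,\;\omega^{-1}\big((1-\beta)r\big)/r\big\},\quad r>0.
\]
This function is nondecreasing because $\omega^{-1}$ is convex and vanishes at $0$.

\begin{Lemma}\label{lem:step}
Suppose that $x^k\to\ox$ and that $\omega$ is a modulus of $\nabla f$ on $\B(\ox,R)$, where $R>\norm{\nabla f(\ox)}$. Then $t_k\ge c\lambda(r_k)$ for all $k$.
\end{Lemma}
\begin{proof}
Since $\norm{d^k}\le G_k$, the segments $[x^k,x^k+d^k]$ lie in $\B(\ox,R)$ for $k$ beyond some $k_0$. If a trial stepsize $t$ violates \eqref{decrease}, the mean value theorem and $D_k\ge\norm{d^k}$ give $\omega(t\norm{d^k})>(1-\beta)\norm{d^k}$. By concavity and $\norm{d^k}>r_k$, we get $\omega(tr_k)>(1-\beta)r_k$, and so $t>\lambda(r_k)$. Thus $t_k\ge\min\{t_{k-1},\gamma\lambda(r_k)\}$ for $k>k_0$. As $\lambda(r_k)$ is nonincreasing in $k$, the claim follows by induction.
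\end{proof}

\section{Global Convergence and Convergence Rates}\label{sec:conv}

Throughout this section, $\{x^k\}$ is generated by Algorithm~\ref{alg}. We first show that stationarity needs no manually controlled errors.

\begin{Proposition}\label{prop:stat}
If $\inf_k f(x^k)>-\infty$, then there are infinitely many null iterations, and every accumulation point of $\{x^k\}$ is stationary.
\end{Proposition}
\begin{proof}
If there are finitely many null iterations, then eventually $r_k=r$ and $\norm{d^k}>r$. By \eqref{decrease}, $\beta r\norm{x^{k+1}-x^k}\le f(x^k)-f(x^{k+1})$, so $\{x^k\}$ converges. Lemma~\ref{lem:step} then shows that each iteration lowers $f$ by at least $c\beta\lambda(r)r^2$, which is impossible. Hence $r_k,\ve_k\to0$.

Let $\ox$ be an accumulation point, and suppose that $\norm{\nabla f}\ge2a>0$ on $\B(\ox,R)$. For large $k$ with $x^k$ in this ball, Lemma~\ref{lem:dir} shows that the iteration is non-null and $\norm{d^k}\ge a$. Therefore the sequence passes infinitely often from $\B(\ox,R/2)$ to the complement of $\B(\ox,R)$. By \eqref{decrease}, each passage lowers $f$ by at least $\beta aR/2$, a contradiction.
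\end{proof}

Here is the global convergence theorem. Case (a) follows the finite length argument of \cite{ama}. In case (b), the angle between $d^k$ and $-\nabla f(x^k)$ may tend to a right angle.

\begin{Theorem}\label{thm:conv}
Let $f$ have the KL property at an accumulation point $\ox$ of $\{x^k\}$. Assume one of the following:
\begin{itemize}
\item[\bf(a)] $\theta\le\mu$;
\item[\bf(b)] $f$ has exponent $q$ at $\ox$, $\nabla f$ is Lipschitz around $\ox$, and $\theta<\mu^{2q-1}$.
\end{itemize}
Then $\nabla f(\ox)=0$, $\sum_k\norm{x^{k+1}-x^k}<\infty$, and $x^k\to\ox$.
\end{Theorem}
\begin{proof}
The numbers $\Delta_k:=f(x^k)-f(\ox)$ decrease to $0$, so $\ox$ is stationary by Proposition~\ref{prop:stat}. If some $\Delta_k$ vanishes, all later iterations are null and we are done. Suppose that all $\Delta_k>0$. By \eqref{decrease} and $t_k\le1$,
\begin{equation}\label{squares}
\beta\norm{x^{k+1}-x^k}^2\le\Delta_k-\Delta_{k+1}\to0.
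\end{equation}
It suffices to find a summable sequence $\{a_k\}$ and $R>0$ such that $\norm{x^{k+1}-x^k}\le a_k$ whenever $k$ is large and $x^k\in\B(\ox,R)$. Indeed, there are arbitrarily large $l$ with $\norm{x^l-\ox}+\sum_{k\ge l}a_k<R$, and from such an index on the sequence stays in the ball. Only non-null iterations have to be considered.

In case (a) we have $\ve_k\le Cr_k$, so $G_k\le C\norm{d^k}$ by Lemma~\ref{lem:dir}. Then \eqref{decrease} and the KL property give
\begin{equation}\label{length}
\norm{x^{k+1}-x^k}\le\frac{\Delta_k-\Delta_{k+1}}{\beta\norm{d^k}}\le C\int_{\Delta_{k+1}}^{\Delta_k}\frac{ds}{\psi(s)}=:a_k.
\end{equation}

In case (b) we may assume that $q>1/2$, since an exponent can always be increased. With the local Lipschitz constant $L$, the descent lemma and \eqref{squares} give
\[
D_k\norm{x^{k+1}-x^k}\le\Delta_k-\Delta_{k+1}+\tfrac L2\norm{x^{k+1}-x^k}^2\le C(\Delta_k-\Delta_{k+1}).
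\]
By Lemma~\ref{lem:dir}, $1/D_k\le4/G_k+\min\{1/r_k,4\ve_k/G_k^2\}$. As $G_k\ge M\Delta_k^q$, we can take
\[
a_k:=C\int_{\Delta_{k+1}}^{\Delta_k}\Big(s^{-q}+\min\big\{1/r_k,\;\ve_ks^{-2q}\big\}\Big)ds.
\]
The terms with $s^{-q}$ are summable. For the others, group the iterations with the same radii $\ve=\ve_1\theta^j$ and $r=r_1\mu^j$. This group contributes at most a constant times
\[
\int_0^\infty\min\big\{1/r,\;\ve s^{-2q}\big\}ds=\frac{2q}{2q-1}\big(\ve r^{1-2q}\big)^{1/(2q)}=C\big(\theta\mu^{1-2q}\big)^{j/(2q)},
\]
which is summable in $j$.
\end{proof}

Neither condition can be relaxed, even for convex functions of two variables.

\begin{Theorem}\label{thm:counter}
Let $q\in(1/2,1)$, $p:=1/(1-q)$, and $f(u,v):=|v|^p/p$. This function has a locally Lipschitz gradient and exponent $q$. If $\theta\ge\mu^{2q-1}$, then there are admissible vectors $g^k$ for which the sequence starting at $(0,1/2)$ is bounded and accumulates at every point of $[0,1]\times\{0\}$. In particular, for any $\theta>\mu$, convergence can fail on a convex polynomial.
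\end{Theorem}
\begin{proof}
The properties of $f$ follow from $p>2$ and $\norm{\nabla f}=(pf)^q$. Write $x^k=(u_k,v_k)$ and take $g^k:=(\pm\ve_k,v_k^{p-1})$. Choose the signs so that $u_k$ increases until it exceeds $1$, then decreases until it is negative, and so on. Since $t_k\le1$, we have $0<v_{k+1}\le v_k$.

By Proposition~\ref{prop:stat}, there are infinitely many null iterations. If $l$ is the last one before $k$, then $\ve_k=\theta\ve_l$ and $v_k^{2(p-1)}\le v_l^{2(p-1)}\le2\ve_lr_l+r_l^2$. The assumption on $\theta$ gives $r_l\le C\ve_l^{1/(2q-1)}\le C\ve_l$. Since $2q/(2q-1)=2(p-1)/(p-2)$, we obtain $v_k^{p-2}\le C\ve_k$. Thus $v_k\to0$, and for large $k$
\[
|u_{k+1}-u_k|=\frac{\ve_k(v_k-v_{k+1})}{v_k^{p-1}}\ge c\,\frac{v_k-v_{k+1}}{v_k}.
\]
Every tail of the series $\sum_k(v_k-v_{k+1})/v_k$ is at least $1$, so it diverges. Also $|u_{k+1}-u_k|\le G_k\to0$. Hence $u_k$ crosses $[0,1]$ infinitely often with vanishing steps. For the last claim, let $p$ be a large even integer.
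\end{proof}

We turn to rates. Put $\psi^{-1}(a):=\sup\{s\in(0,\bar s)\mid\psi(s)\le a\}$, where $\sup\emptyset:=0$. The first part of the next theorem needs no assumption on $f$ beyond the KL property. The algorithm does not use $\psi$, $\omega$, $q$, or $\nu$.

\begin{Theorem}\label{thm:rate}
Let $\theta\le\mu$, let $f$ have the KL property at an accumulation point $\ox$ of $\{x^k\}$, and let $\omega$ be a modulus of $\nabla f$ on a ball centered at $\ox$. Then for all large $k$
\[
\Delta_k:=f(x^k)-f(\ox)\le\psi^{-1}(Cr_k),\qquad\norm{x^k-\ox}\le C\int_0^{\Delta_k}\frac{ds}{\psi(s)},
\]
and for all small $r$ at most $C\psi^{-1}(Cr)/(r^2\lambda(r))$ non-null iterations have $r_k=r$.

If $f$ has exponent $q$, $\nabla f$ is $\nu$-H\"older around $\ox$, and $\kappa:=q(1+\nu)-\nu$, the following hold:
\begin{itemize}
\item[\bf(i)] If $\kappa<0$, then $x^k=\ox$ for all large $k$.
\item[\bf(ii)] If $\kappa=0$, then $\Delta_k$ and $\norm{x^k-\ox}$ are bounded by a geometric sequence tending to $0$.
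\item[\bf(iii)] If $\kappa>0$, then the estimates \eqref{rates} hold.
\end{itemize}
\end{Theorem}
\begin{proof}
By Theorem~\ref{thm:conv}, $x^k\to\ox$ and $\nabla f(\ox)=0$. Summing \eqref{length} gives the bound on $\norm{x^k-\ox}$. If $l$ is the last null iteration before $k$, then $G_l\le r_l+2\ve_l\le Cr_k$, and so $\Delta_k\le\Delta_l\le\psi^{-1}(Cr_k)$. By \eqref{decrease} and Lemma~\ref{lem:step}, each non-null iteration with $r_k=r$ lowers $f$ by at least $cr^2\lambda(r)$. This proves the first part.

In the H\"older case, $\Delta_k\le Cr_k^{1/q}$, $\norm{x^k-\ox}\le C\Delta_k^{1-q}$, and $\lambda(r)\ge cr^{1/\nu-1}$ for small $r$. Thus at most $Cr^{-\kappa/(q\nu)}$ non-null iterations have radius $r$, where $r$ runs through a geometric sequence. If $\kappa<0$, this number is eventually less than $1$. If $\kappa=0$, it is bounded, so $r_k$ decays geometrically in $k$. If $\kappa>0$, summation gives $k\le Cr_k^{-\kappa/(q\nu)}$, which yields \eqref{rates}.
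\end{proof}

\begin{Remark}\label{rem:calls}
{\bf(i)} In the H\"older case with $\bar t_k=t_{k-1}$, the number of rejected stepsizes in the first $k$ iterations is $\log_\gamma t_k=O(\log(1/r_k))=O(k)$. If $\nu=1$, it is $O(k)$ for any choice of $\bar t_k$. In both cases, \eqref{rates} also holds with $k$ counting function and gradient evaluations.

{\bf(ii)} Suppose that $f(x')\le f(x)+\langle\nabla f(x),x'-x\rangle+\frac L2\norm{x'-x}^2$ everywhere, and replace the linesearch by stepsizes from a compact subinterval of $(0,2/L)$. Then \eqref{decrease} holds for some $\beta>0$, and Lemma~\ref{lem:step} holds with $\lambda\equiv1$. Hence Proposition~\ref{prop:stat} and Theorems~\ref{thm:conv} and \ref{thm:rate} remain valid for constant stepsizes, with the rates for $\nu=1$.
\end{Remark}

\section{Construction of Hard Functions in Fixed Dimension}\label{sec:cells}

A {\em first-order method} makes successive queries, each answered by the exact value and gradient of the objective, and outputs a point $x^k$ after $k$ queries. Queries and outputs are Borel functions of the previous answers and of an independent random seed. A {\em strategy} is a method without a seed. If a function is given by different smooth formulas on different sets, the answer at a point is computed from the formula in force there.

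In this section $n\ge5+3/\nu$ and $m:=n-1$. We write $x=(t,y)\in\R\times\R^m$ and call $t$ the time. Constants depend only on $n$ and $\nu$.

The idea is as follows. The function increases with $t$ except in a narrow channel, along which it decreases. Smoothness forces a channel of depth $H$ to have radius at least $H^{1/(1+\nu)}$, so a method could follow a deep channel with long steps. To prevent this, the channel repeatedly widens into a chamber with a rising floor and leaves it at a random place. Smaller copies of the same structure, placed on the floor, lead to that exit. Thus no stationary point is created.

\subsection{Building blocks}

The following pointwise criterion lets us verify H\"older continuity piece by piece. Put
\[
Q(F):=\norm{\nabla^2F}\cdot\norm{\nabla F}^{1/\nu-1}.
\]

\begin{Lemma}\label{lem:holder}
If $F$ is ${\cal C}^2$-smooth around a segment $[x,x']$ and $Q(F)\le A$ on it, then $\norm{\nabla F(x)-\nabla F(x')}\le4A^\nu\norm{x-x'}^\nu$.
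\end{Lemma}
\begin{proof}
Let $d:=\norm{\nabla F(x)-\nabla F(x')}>0$. We may assume that $\norm{\nabla F(x)}\ge d/2$. Move from $x$ toward $x'$ until the gradient first differs from $\nabla F(x)$ by $d/4$. On the way $\norm{\nabla F}\ge d/4$, and hence $d/4\le A(d/4)^{1-1/\nu}\norm{x-x'}$.
\end{proof}

We say that $F$ has {\em scale} $\ell\ge1$ at a point if $\norm{\nabla F}\le C\ell^\nu$ and $\norm{\nabla^2F}\le C\ell^{\nu-1}$ there. This implies $Q(F)\le C$.

Put $\sigma:=(2m-5)/(2m-3)$. We have $m\ge7$ and $1/(1+\nu)\le(m-4)/(m-1)$. Therefore
\[
m\sigma(1-\sigma)>1\quad\text{and}\quad m\Big(\sigma^2-\frac1{1+\nu}\Big)>1,
\]
since these inequalities reduce to $2m>9$ and $4m^2-10m+9>0$. Fix $\alpha<\sigma$ so close to $\sigma$ that $m\alpha(1-\sigma)>1$ and $m(\alpha\sigma-\frac1{1+\nu})>1$. For $T\ge1$ define
\[
T':=T^\sigma,\quad b:=T^\alpha,\quad w:=T^{\frac1{\sigma(1+\nu)}},\quad b':=T^{\alpha\sigma},\quad w':=T^{\frac1{1+\nu}}.
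\]
Thus $b',w'$ are the values of $b,w$ for $T'$. For some $\eta_0>0$ we have
\begin{equation}\label{ratios}
\max\Big\{\frac{w'}w,\;\frac b{T'},\;\frac{T'}T,\;T\Big(\frac{b'}b\Big)^m,\;T\Big(\frac{w'}{b'}\Big)^m,\;T\Big(\frac wb\Big)^m\Big\}\le T^{-\eta_0}.
\end{equation}
Below, $T_*$ is a sufficiently large constant, and all sizes satisfy $T\ge T_*^\sigma$. In particular, $2\le w'\le w/2$ and $w,b'\le b/20$.

Fix a nonincreasing ${\cal C}^\infty$ function $\phi$ with $\phi=1$ on $(-\infty,1/2]$, $\phi=0$ on $[9/10,\infty)$, and $|\phi'|\le3$. A {\em switch} from $a$ to $a'$ on $[s,s+\tau]$ is the function $t\mapsto a'+(a-a')\phi((t-s)/\tau)$. In any dimension, let
\[
h(z):=1-\int_{\norm z}^1\big(1-\phi(s)\big)ds.
\]
This function is smooth, convex, radially nondecreasing, and $1$-Lipschitz. It majorizes $\norm z$ and equals it for $\norm z\ge1$. For $r\ge2$ and $z\in\R^m$ define the {\em bump}, the {\em cone}, and the {\em channel}
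\[
\phi_r(z):=\phi\Big(\frac{\norm z}r\Big),\quad v_r(z):=\int_{\norm z}^\infty\big(1-\phi(s)\big)\phi\Big(\frac s{4r}\Big)ds,\quad P_r(H,z):=H\phi_r(z)+v_r(z).
\]
The cone is radially nonincreasing, vanishes for $\norm z\ge4r$, and equals a constant minus $h(z)$ for $\norm z\le2r$. Its radial derivative is therefore $-1$ for $1\le\norm z\le2r$. Moreover,
\begin{equation}\label{cone}
0\le v_r\le4r,\qquad\norm{\nabla v_r}\le1,\qquad\norm{\nabla^2v_r(z)}\le C/(1+\norm z).
\end{equation}

\subsection{Random cells}

A {\em cell} of size $T$ and initial depth $H\in[0,4T^{1/\sigma}]$ consists of a random function $U$ on $[0,T]\times\R^m$ and a random exit point $e\in\B(0,b/8)$. If $T<T_*$, the cell is {\em trivial}: $e:=0$ and $U:=P_w(H+4t,y)$. For $T\ge T_*$ it is defined recursively. Let
\[
\tau:=100b,\qquad K:=\Big\lfloor\frac{T-7\tau}{T'+\tau}\Big\rfloor,\qquad s_i:=4\tau+(i-1)(T'+\tau).
\]
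Divide $[0,T]$ into the {\em entrance} $[0,3\tau]$, the {\em windows} $I_i:=[s_i,s_i+T']$ for $i=1,\ldots,K$, the {\em exit} $[T-3\tau,T]$, and the $K+1$ closed intervals between them, called {\em transits}. Each transit has length at least $\tau$.

Choose independently points $\xi_1,\ldots,\xi_{K+1}$, uniform in $\B(0,b/8)\subset\R^m$, and cells $(U_i,e_i)$, $i=1,\ldots,K$, of size $T'$ and initial depth $4s_i$. Put $e:=\xi_{K+1}$. Define a curve $\Gamma$ and two cutoffs $\chi,\zeta$ as follows.
\begin{itemize}
\item On the entrance, $\Gamma=0$. On its three consecutive thirds, $\zeta$ switches from $0$ to $1$, then $\chi$ switches from $0$ to $1$, and then $\zeta$ switches back to $0$.
\item On transits and windows, $\chi=1$ and $\zeta=0$. During the first $\tau$ time units of the first transit, $\Gamma$ switches from $0$ to $\xi_1$. During the first $\tau$ time units of the transit after $I_i$, it switches from $\xi_i+e_i$ to $\xi_{i+1}$ and then stays there.
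\item On the exit, $\Gamma=e$. On its three thirds, $\zeta$ switches to $1$, then $\chi$ switches to $0$, and then $\zeta$ switches back to $0$.
\end{itemize}
Put $z:=y-\Gamma(t)$. Let $R:=b$ on the entrance and $R:=w$ elsewhere. Define
\begin{align}
U&:=(1-\chi)P_w(H+4t,z)+\chi\big[H\phi_b(y)+P_{w'}(4t,z)\big]+\zeta v_R(z)&&\text{outside the windows},\label{cell}\\
U&:=H\phi_b(y)+U_i(t-s_i,y-\xi_i)&&\text{for }t\in I_i.\label{window}
\end{align}

The first lemma gives the analytic properties of cells. Its constants do not depend on the depth of the recursion.

\begin{Lemma}\label{lem:cell}
Every realization of a cell has the following properties:
\begin{itemize}
\item[\bf(i)] $U$ is ${\cal C}^\infty$-smooth, vanishes for $\norm y\ge4b$, and satisfies $0\le U\le H+4t+8b$. It equals $P_w(H+4t,y)$ for $t$ near $0$ and $P_w(H+4t,y-e)$ for $t$ near $T$.
\item[\bf(ii)] At every point, $F:=2t-U$ satisfies $\norm{\nabla F}\ge1$ and has some scale $\ell\in[1,w]$.
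\end{itemize}
\end{Lemma}
\begin{proof}
Assertion (i) follows by induction, since \eqref{cell} and \eqref{window} agree near the ends of each window. As $\norm\Gamma\le b/4$ and $w,b'\le b/20$, we have $\phi_b(y)=1$ around all points with $\norm z\le4w$ or $\norm{y-\xi_i}\le4b'$.

Consequently, near any point of a window, $F$ is either a translate of $2t-U_i$ plus a constant, or the function $2t-H\phi_b(y)$. The latter has $\partial_tF=2$ and scale $w$, because $H\le4w^{1+\nu}$. By induction it remains to verify (ii) for formula \eqref{cell}; a trivial cell is the case $\chi=\zeta=0$. Write $\rho:=\norm z$.

{\em Lower bound.} We have $|\chi'|,|\zeta'|\le3/(100b)$ and $\norm{\Gamma'}\le3/200$. By \eqref{cone}, the cone terms contribute at most $1/2$ to $|\partial_tF|$. Where $\zeta<1$, the function $\chi$ is locally constant and equals $0$ or $1$. Put $R_0:=R$ if $\zeta=1$, put $R_0:=w$ if $\zeta<1$ and $\chi=0$, and put $R_0:=w'$ if $\zeta<1$ and $\chi=1$. In each case, $v_{R_0}(z)$ occurs in \eqref{cell} with coefficient at least $1$. There are three regions.
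\begin{itemize}
\item If $\rho\le1$, the bump terms add up to $H+4t$. Hence $\partial_tF\le-3/2$.
\item If $1\le\rho\le2R_0$, all terms of $U$ are nonincreasing in $\rho$. (For $\phi_b(y)$, either $y=z$ or $\phi_b=1$.) The cone $v_{R_0}$ gives $\partial_\rho F\ge1$.
\item If $\rho\ge2R_0$, the only bump term left is $\chi H\phi_b(y)$. It is nonincreasing in $t$, since $\chi'>0$ only on the entrance with $R_0=b$, where $\phi_b(y)=0$. Hence $\partial_tF\ge3/2$.
\end{itemize}

{\em Upper bounds.} Put $\ell:=1$ if $\rho<w'/2$, put $\ell:=w'$ if $w'/2\le\rho<w/2$, and put $\ell:=w$ if $\rho\ge w/2$. The second derivatives of $\chi,\zeta$ are $O(b^{-2})$, and $\Gamma''=O(b^{-1})$. By \eqref{cone}, the cone terms have gradient $O(1)$ and Hessian $O(1/\ell)$. In the three regions, the bump terms add up to
\[
H+4t,\qquad H+4t-4t\chi\big(1-\phi_{w'}(z)\big),\qquad(1-\chi)(H+4t)\phi_w(z)+\chi H\phi_b(y),
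\]
respectively. The first expression has scale $1$. Apart from $H+4t$, the second is $T=(w')^{1+\nu}$ times a function whose derivatives of order $j=1,2$ are $O((w')^{-j})$. The third is $T^{1/\sigma}=w^{1+\nu}$ times a function whose derivatives of order $j=1,2$ are $O(w^{-j})$. Thus $F$ has scale $\ell$.
\end{proof}

Next we describe what a nontrivial cell hides. For $i=1,\ldots,K$, let $Y_i$ be the set of points $(t,y)$ with $t>s_i+T'$ that satisfy one of the following conditions:
\begin{itemize}
\item $t$ is in a transit and $\norm{y-\Gamma(t)}\le4w'$;
\item $t\in I_l$ and $\norm{y-\xi_l}\le4b'$ for some $l$;
\item $t$ is in the exit and $\norm{y-e}\le4w$.
\end{itemize}
At all other points with $t>s_i+T'$, the function $U$ gives the same answers as $\chi H\phi_b(y)$. The {\em exit set} is $X:=Y_K$. The {\em truncated cell} $\widetilde U$ equals $U$ for $t\le s_K+T'$ and $\chi H\phi_b(y)$ afterwards. It is independent of $e$ and gives the same answers as $U$ outside $X$. Queries with $t\notin[0,T]$ are allowed and return no information.

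The following lemma is the core of the lower bound. Put $\eta:=\eta_0/4$.

\begin{Lemma}\label{lem:hide}
For $T\ge T_*$ there are integers $N(T)\in[cT,T]$ such that, for every initial depth and every strategy, the probability that one of the first $N(T)$ queries to $\widetilde U$ lies in $X$ is at most $T^{-\eta}$.
\end{Lemma}
\begin{proof}
We use the following fact. Suppose that $a,a'$ are independent and uniform in balls of $\R^m$ with radii at least $r_0$. Then for fixed $u\in[0,1]$, the point $(1-u)a+ua'$ lies in a given ball of radius $r$ with probability at most $(2r/r_0)^m$. This holds because one of the two coefficients is at least $1/2$.

If $T'<T_*$, put $N(T):=1$. The first query is a fixed point, and on the last transit $\Gamma$ is a convex combination of $\xi_K$ and $e$. So the probability in question is at most $C(w/b)^m\le T^{-\eta}$.

Now let $T'\ge T_*$ and $N':=N(T')$. Let $V_i$ be the function equal to $U$ for $t<s_i$, to $H\phi_b(y)+\widetilde U_i(t-s_i,y-\xi_i)$ on $I_i$, and to $\chi H\phi_b(y)$ afterwards. Let $X_i$ be the exit set of $U_i$, translated by $(s_i,\xi_i)$. Outside $X_i\cup Y_i$, the functions $V_i$ and $\widetilde U$ give the same answers.

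We simulate the strategy in $K$ rounds and keep a list of queries and answers, initially empty. In round $i$, continue the strategy from the current list for $N'$ queries, answering them by $V_i$. If none of them lies in $X_i$, append them to the list. Otherwise the round {\em fails} and the list is left unchanged. Let ${\cal F}_i$ be the $\sigma$-field generated by $\xi_1,\ldots,\xi_i$ and the first $i$ smaller cells. The outcome of round $i$ is ${\cal F}_i$-measurable.

Given ${\cal F}_{i-1}$ and $\xi_i$, round $i$ is a strategy making $N'$ queries to $\widetilde U_i$. By induction, it fails with conditional probability at most $(T')^{-\eta}$. The number of failures minus the sum of their conditional probabilities has second moment at most $K$, being a sum of $K$ martingale differences bounded by $1$. So, except with probability $K^{-1/3}$, there are at most $K(T')^{-\eta}+K^{2/3}$ failures. The final list then has length at least
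\[
N(T):=N'\big\lfloor K\big(1-(T')^{-\eta}\big)-K^{2/3}\big\rfloor.
\]

Each query of round $i$, whether kept or not, is determined by ${\cal F}_{i-1}$, $\xi_i$, and $\widetilde U_i$. It is thus independent of $e_i,\ldots,e_K$ and $\xi_{i+1},\ldots,\xi_{K+1}$. On the transit after $I_l$, $l\ge i$, we have $\Gamma=(1-u)(\xi_l+e_l)+u\xi_{l+1}$, where $u$ depends only on $t$. Condition on the query and on $\xi_l$, and apply the initial fact to $\xi_l+e_l$ and $\xi_{l+1}$. Treating windows and the exit directly, we see that the query lies in $Y_i$ with probability at most
\[
C\big[(w'/b')^m+(b'/b)^m+(w/b)^m\big].
\]
There are $KN'\le T$ queries in all. By \eqref{ratios}, except with probability $CT^{-\eta_0}$, no query of any round $i$ lies in $Y_i$. In that case all answers on the list are those of $\widetilde U$. The list is then an initial part of the true run, and it avoids $X$ because $X\subset Y_i$ for all $i$. Since $K\ge T^{\eta_0}/2$, the total exceptional probability is at most $K^{-1/3}+CT^{-\eta_0}\le T^{-\eta}$.

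Finally, \eqref{ratios} gives
\[
N(T)/T\ge\big(1-CT^{-\sigma\eta}\big)N(T')/T'.
\]
The sum of the terms $CT^{-\sigma\eta}$ over those sizes $T,T^\sigma,T^{\sigma^2},\ldots$ that are at least $T_*$ does not exceed $C\sum_{j\ge0}T_*^{-\eta\sigma^{1-j}}$. This is at most $1/2$ for large $T_*$. Hence $N(T)/T\ge\frac12T_*^{-1/\sigma}$.
\end{proof}

\subsection{Embedding a cell into a cone}

We now build a function that looks like a cone both far away and near its minimizer. This will allow us to nest infinitely many such functions.

\begin{Proposition}\label{prop:F}
For all large $T$ there are random functions $F,\widetilde F$ on $\R^n$, a random point $x^*=(t^*,e)$, and a random set $Z$ with $\B(x^*,2)\subset Z\subset{\rm int}\,\B(0,8T)$, such that the following hold:
\begin{itemize}
\item[\bf(i)] $F$ is continuous, and it is ${\cal C}^\infty$-smooth off $x^*$. It equals $2\norm x$ on a neighborhood of $\{\norm x\ge8T\}$ and $F(x^*)+\frac12\norm{x-x^*}$ on $\B(x^*,2)$. Also $F(0)\le2$, and $|F|\le CT$ on $\B(0,8T)$.
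\item[\bf(ii)] $\frac12\le\norm{\nabla F}\le CT^\nu$ off $x^*$, and $Q(F)\le C$ where $\norm{x-x^*}\ge1/2$.
\item[\bf(iii)] Outside $Z$, we have $F\ge F(x^*)+2T$, and $F$ gives the same answers as $\widetilde F$.
\item[\bf(iv)] $t^*$ is uniform in $\{4T,5T\}$ and independent of $\widetilde F$. For every strategy, the probability that one of the first $N(T)$ queries to $\widetilde F$ lies in $Z$ is at most $2T^{-\eta}$.
\end{itemize}
\end{Proposition}
\begin{proof}
Take a cell $(U,e)$ of size $T$ and initial depth $12T$, and an independent $t^*$ as in (iv). Let $H(t):=4(t+2T)$ for $t\le t^*-w/100$, and let $H'$ switch from $4$ to $0$ on $[t^*-w/100,t^*+w/100]$ and then stay $0$. Let $\chi_1$ switch from $0$ to $1$ on $[-2T,-T]$, switch back to $0$ on $[6T,7T]$, and be constant on the remaining intervals. Define $F_0:=2h(x)-W$, where
\[
W:=\begin{cases}
\chi_1(t)P_w(H(t),y)&\text{if }t<T,\\
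U(t-T,y)&\text{if }T\le t\le2T,\\
\chi_1(t)P_w(H(t),y-e)&\text{if }t>2T.
\end{cases}
\]
By Lemma~\ref{lem:cell}(i), $W$ is smooth and supported in $\{-2T\le t\le7T,\;\norm y\le4b\}$. Outside the cell, let $\rho$ denote $\norm y$ for $t<T$ and $\norm{y-e}$ for $t>2T$.

{\em Gradient of $F_0$.} For $t<T$, the function $W$ is nonincreasing in $\rho$. If $t\le-T$, then also $\partial_tW\ge0\ge\partial_th$, so $\norm{\nabla F_0}\ge2\norm{\nabla h}=2$. If $-T\le t<T$, then $\partial_tF_0\le-2$ for $\rho\le1$ and $\partial_\rho F_0\ge1$ for $1\le\rho\le2w$. For $\rho\ge2w$ we have $\partial_tW=0$, and again $\norm{\nabla F_0}\ge2$.

For $t\ge T$ and $\norm y>4b$, we have $F_0=2\norm x$. For $t\ge T$ and $\norm y\le4b$, write $F_0=(2t-W)+E$. Here $E:=2\norm x-2t$ has gradient at most $1/10$ and Hessian $O(1/T)$. On the cell, $\norm{\nabla(2t-W)}\ge1$ by Lemma~\ref{lem:cell}. For $t\ge t^*+w/100$ the same holds because $\partial_tW\le0$. For $2T<t\le t^*+w/100$, the three ranges of $\rho$ give the same bound outside the set
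\[
D:=\{|t-t^*|\le w/100,\;\rho\le1\}.
\]
Thus $\norm{\nabla F_0}\ge9/10$ outside $D$.

On the cell, $F_0$ has a scale in $[1,w]$ by Lemma~\ref{lem:cell}. Elsewhere it has scale $1$ if $\rho<w/2$ and scale $w$ if $\rho\ge w/2$. This follows from \eqref{cone}, from $\norm{\nabla^2h(x)}\le C/(1+\norm x)$, and from the bounds $|H|\le CT\le Cw^{1+\nu}$, $|H'|\le4$, $|H''|\le C/w$ on the support of $\chi_1$.

{\em Modification near $x^*$.} On $B^*:=\B(x^*,w/2)$, the function $F_0$ equals $2\norm x-H(t)+h(y-e)$ plus a constant. There it is convex, $3$-Lipschitz, and satisfies
\[
F_0(x)-F_0(x^*)\ge2|t-t^*|-\tfrac w{25}+\norm{y-e}-1-\tfrac1{10}\norm{x-x^*}\ge\tfrac9{10}\norm{x-x^*}-\tfrac w{20}.
\]
Put $J(x):=F_0(x^*)+w/20+\frac12\norm{x-x^*}$. For large $w$, we get $F_0\ge J+1$ on $B^*\setminus\B(x^*,w/3)$ and $J\ge F_0+1$ on $\B(x^*,w/100+2)\supset D$. Define
\[
F:=\tfrac12\big(F_0+J+h(F_0-J)\big)\;\text{ on }B^*,\qquad F:=F_0\;\text{ elsewhere}.
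\]
The map $(a,a')\mapsto\frac12(a+a'+h(a-a'))$ is convex and nondecreasing in each variable. It majorizes $\max\{a,a'\}$, with equality when $|a-a'|\ge1$. Hence $F$ is convex on $B^*$, equals $F_0$ near the boundary of $B^*$, equals $J$ on $\B(x^*,2)$, and satisfies $F\ge J$ on $B^*$. By convexity,
\[
\norm{\nabla F(x)}\ge\frac{F(x)-F(x^*)}{\norm{x-x^*}}\ge\frac12\quad\text{on }B^*\setminus\{x^*\}.
\]
Also $F$ has scale $1$ at the points of $B^*$ with $\norm{x-x^*}\ge1/2$. This proves (i) and (ii).

{\em The hidden set.} Let $Z$ be the union of the translated exit set of the cell and the tube $\{2T\le t\le7T,\;\norm{y-e}\le4w\}$, which contains $B^*$. Define $\widetilde F$ as $F_0$, but with $\widetilde U$ in place of $U$ and with $W$ replaced by $0$ for $t>2T$. Then $\widetilde F$ is independent of $(t^*,e)$ and gives the answers of $F$ outside $Z$.

We have $F(x^*)=-2t^*-8T+O(b)\le-15T$. If $-2T\le t\le2T$, then $F\ge2|t|-4(t+2T)-8b\ge-13T$. At all other points outside $Z$, $F\ge0$. This proves (iii). A strategy for $\widetilde F$ is a strategy for $\widetilde U$, and its queries are independent of $e$. So (iv) follows from Lemma~\ref{lem:hide} and $CT(w/b)^m\le T^{-\eta}$.
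\end{proof}

\section{Optimality of the Convergence Rates}\label{sec:opt}

Let ${\cal F}_n(\nu,q,L,M)$ be the class of coercive ${\cal C}^1$-smooth functions $f$ on $\R^n$ with the following properties. The gradient is $\nu$-H\"older on $\R^n$ with constant $L$. There is a unique stationary point $\ox$, and $0<f(0)-f(\ox)\le1$. Finally,
\[
\norm{\nabla f(x)}\ge M\big(f(x)-f(\ox)\big)^q\quad\text{whenever }f(x)\le f(0).
\]
Suppose that $\kappa=q(1+\nu)-\nu>0$. By Theorem~\ref{thm:rate} and Remark~\ref{rem:calls}, Algorithm~\ref{alg} with $\theta\le\mu$ and $\bar t_k=t_{k-1}$ attains \eqref{rates} on this class, with $k$ counting queries. The main theorem of this section shows that no method does better, even with exact gradients and knowledge of all the constants.

\begin{Theorem}\label{thm:lower}
Let $\nu\in(0,1]$, $q\in(\frac\nu{1+\nu},1)$, and $n\ge5+3/\nu$. There are constants $L,M,c>0$ and a random function $f\in{\cal F}_n(\nu,q,L,M)$ such that, for every first-order method, with probability one
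\begin{equation}\label{lower}
\limsup_{k\to\infty}k^{\nu/\kappa}\big(f(x^k)-f(\ox)\big)\ge c\quad\text{and}\quad\limsup_{k\to\infty}k^{(1-q)\nu/\kappa}\norm{x^k-\ox}\ge c.
\end{equation}
Consequently, for every method there is a fixed function in this class for which \eqref{lower} holds with probability one.
\end{Theorem}
\begin{proof}
Constants may now depend on $q$. Put $p:=1/(1-q)$, so that $p-1-\nu=p\kappa>0$. Fix a small $R_1>0$ and define
\[
a_i:=R_i^{p-1},\qquad\ell_i:=a_i^{1/\nu},\qquad T_i:=R_i/\ell_i=R_i^{-p\kappa/\nu},\qquad R_{i+1}:=\ell_i/16.
\]
Then $T_1$ is large, $T_{i+1}\ge2T_i$, and $a_{i+1}\le a_i/4$. Take independent objects $(F_i,\widetilde F_i,x_i^*,Z_i)$ from Proposition~\ref{prop:F} with sizes $T_i$. Put
\[
z_1:=0,\qquad z_{i+1}:=z_i+\ell_ix_i^*,\qquad B_i:=\B(z_i,8R_i),\qquad B_i':=\B(z_i,16R_i).
\]
Thus $B_{i+1}'=\B(z_{i+1},\ell_i)\subset B_i$, and the balls shrink to a point $\ox$. Define
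\[
f(x):=A_i+a_i\ell_iF_i\big((x-z_i)/\ell_i\big)\quad\text{on }B_i\setminus B_{i+1}',
\]
using the formula with $i=1$ also outside $B_1$. On the annulus $B_{i+1}'\setminus B_{i+1}$, let $f$ be radial about $z_{i+1}$, with radial derivative switching from $2a_{i+1}$ to $a_i/2$ on $[\ell_i/2,\ell_i]$. Put $A_1:=0$, and let continuity determine all other additive constants. By Proposition~\ref{prop:F}(i), $f$ is coercive and is smooth off $\ox$.

{\em Regularity.} On $B_i\setminus B_{i+1}$, the oscillation of $f$ is $O(a_iR_i)=O(R_i^p)$ and the gradient is $O(a_iT_i^\nu)=O(R_i^\nu)$. Hence $f$ extends to a ${\cal C}^1$-smooth function with $\nabla f(\ox)=0$, and its oscillation on $B_i$ is $O(R_i^p)$. There is no other stationary point, so $\ox$ is the minimizer.

Since $\ell_i=a_i^{1/\nu}$, the rescaling of $F_i$ does not change $Q$. On the annuli, $Q(f)\le C(a_i/\ell_i)a_i^{1/\nu-1}=C$. Lemma~\ref{lem:holder} gives the H\"older estimate on segments that miss $\ox$, and by continuity on all segments.

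{\em KL inequality.} On $B_i\setminus B_{i+1}'$, we have $\norm{\nabla f}\ge a_i/2$ and $f-f(\ox)\le CR_i^p=Ca_i^{1/q}$. On $B_i'\setminus B_i$ with $i\ge2$, the radial derivative is nondecreasing and at least $2a_i$. Therefore
\[
f-f(\ox)\le CR_i^p+8R_i\norm{\nabla f}\le C\norm{\nabla f}^{1/q},
\]
where we used $R_i=a_i^{1/(p-1)}$. The KL inequality thus holds on $B_1$, which contains $\{f\le f(0)\}$. Also $0<f(0)-f(\ox)\le CR_1^p\le1$. So $f$ belongs to the required class.

{\em Function values.} Put $\widehat Z_i:=z_i+\ell_iZ_i$. Comparing with the value of $f$ on the boundary of $B_{i+1}'$ and using Proposition~\ref{prop:F}(iii), we get
\begin{equation}\label{gap}
f-f(\ox)\ge a_i\ell_i\big(2T_i-\tfrac12\big)\ge R_i^p=T_i^{-\nu/\kappa}\quad\text{on }B_i\setminus\widehat Z_i.
\end{equation}
This also holds outside $B_i$. Indeed, $f$ is coercive and has no stationary point there, so it is bounded below by its values on the boundary of $B_i$.

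By conditioning on the seed, we may assume that the method is a strategy. Let $\widetilde f_i$ equal $f$ outside $B_i$ and $A_i+a_i\ell_i\widetilde F_i((x-z_i)/\ell_i)$ on $B_i$. It gives the answers of $f$ outside $\widehat Z_i$. Put $k_i:=N(T_i)-1$. Let $\widetilde x_i$ be the output after $k_i$ queries to $\widetilde f_i$, and regard it as one more query. Given the first $i-1$ random objects, this run is a strategy for $\widetilde F_i$. By Proposition~\ref{prop:F}(iv), it avoids $\widehat Z_i$ except with probability $2T_i^{-\eta}$. These probabilities are summable. Hence, almost surely, $x^{k_i}=\widetilde x_i\notin\widehat Z_i$ for all large $i$. As $k_i\ge cT_i$ for large $i$, \eqref{gap} gives the first inequality in \eqref{lower}.

{\em Distances.} Given the first $i-1$ objects, $\widetilde x_i$ is independent of $t_i^*$. The two possible time coordinates of $z_{i+1}$ differ by $R_i$. So the event $\norm{\widetilde x_i-z_{i+1}}\ge R_i/2$ has conditional probability at least $1/2$. It is determined by the first $i$ objects, and therefore almost surely it occurs for infinitely many $i$. Since $\norm{\ox-z_{i+1}}\le\ell_i\le R_i/4$, we get
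\[
\norm{x^{k_i}-\ox}\ge R_i/4=\tfrac14T_i^{-(1-q)\nu/\kappa}
\]
infinitely often. This is the second inequality. The last assertion follows from Fubini's theorem.
\end{proof}

For $\nu=1$, Theorem~\ref{thm:lower} shows that the rate $k^{-(1-q)/(2q-1)}$ of \cite{ab,kmt} is optimal on $\R^n$ for every $n\ge8$ and every $q\in(1/2,1)$. A single function from Proposition~\ref{prop:F} gives a nonasymptotic bound. For $\nu=1$ this is the bound of \cite{cdhs}, now in dimension $8$.

\begin{Corollary}\label{cor:stat}
Let $n\ge5+3/\nu$. There is $c>0$ with the following property. Let $L,\Delta,\delta>0$ be such that $S:=\Delta L^{1/\nu}\delta^{-1-1/\nu}\ge1/c$. Then there is a random smooth function $f$ on $\R^n$, with $\nu$-H\"older constant of $\nabla f$ at most $L$ and $f(0)-\inf f\le\Delta$, such that for every first-order method, with probability at least $1/2$, $\norm{\nabla f}>\delta$ at each of the first $\lfloor cS\rfloor$ queries.
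\end{Corollary}
\begin{proof}
In Proposition~\ref{prop:F}, replace $\norm{x-x^*}$ by $h(x-x^*)$ on $\B(x^*,1)$. The resulting function $F$ is smooth with $Q(F)\le C$, so $\nabla F$ has a H\"older constant $C_1$ independent of $T$. Put $\ell:=(4C_1\delta/L)^{1/\nu}$ and $f(x):=4\delta\ell F(x/\ell)$. Then $\nabla f$ has H\"older constant $L$, and $f(0)-\inf f\le C\delta\ell T$. The latter equals $\Delta$ when $T$ is a suitable constant multiple of $S$. Outside $\ell Z$ we have $\norm{\nabla f}\ge2\delta$. It remains to apply Proposition~\ref{prop:F}(iii) and (iv).
\end{proof}

The last result shows that a dimension of order $1/\nu$ is necessary. Its proof combines the random warm start of Aldous \cite{aldous} with a grid search in the spirit of Vavasis \cite{vavasis}.

\begin{Proposition}\label{prop:low}
Let $n<2+2/\nu$, so that $\pi:=n(1+\nu)/(n+2+2\nu)<1$. The following assertions hold:
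\begin{itemize}
\item[\bf(i)] Let $\nabla f$ be $\nu$-H\"older with constant $L$, let $f(x^0)-\inf f\le\Delta$, and put $S:=\Delta L^{1/\nu}\delta^{-1-1/\nu}$. A randomized method, given $x^0,\nu,L,\Delta,\delta$, finds $x$ with $f(x)\le f(x^0)$ and $\norm{\nabla f(x)}\le\delta$ using $O(1+S^\pi)$ queries in expectation.
\item[\bf(ii)] If $\kappa>0$ and $\pi'\in(\pi,1)$, there is a method such that $f(x^k)-f(\ox)=O(k^{-\nu/(\pi'\kappa)})$ almost surely for each $f\in{\cal F}_n(\nu,q,L,M)$. Thus the conclusion of Theorem~{\rm\ref{thm:lower}} fails in these dimensions.
\end{itemize}
\end{Proposition}
\begin{proof}
After rescaling, assume that $x^0=0$, $L=1$, $\delta=2$, and $f(0)-\inf f\le T$, where $1\le T=O(1+S)$. Put $F:=f+h$, and let $C_1$ be a H\"older constant of $\nabla F$ depending only on $n,\nu$. The set $\{F\le F(0)\}$ lies in $B:=\B(0,T+1)$, and $f\le f(0)$ on it. It suffices to find a point of this set with $\norm{\nabla F}\le1$.

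A {\em descent step} moves by the length $c_1:=(2C_1)^{-1/\nu}$ along $-\nabla F$. If $\norm{\nabla F}>1$ at its start, then $F$ decreases along the whole step, by at least $c_1/2$ in total. Put $N:=\lceil T^\pi\rceil$. The method has three phases.

First, query $0$ and $N$ independent uniform points of $B$, and let $v$ be the least value of $F$ found. By exchangeability, the set $\Omega:=\{F<v\}\subset B$ has expected volume at most ${\rm vol}(B)/(N+1)$. From the best point, $O(N)$ descent steps either finish the task or reach a point $x'$ with $F(x')\le v-5N$.

Second, divide $\R^n$ into closed cubes of diameter $s$, where $C_1s^{1+\nu}=N$. One query at the center of a cube gives an affine function within $N$ of $F$ on that cube. Call the cube {\em low} if the minimum of this affine function on it is at most $v-4N$, and mark a point where the minimum is attained. Every cube meeting $\{F\le v-5N\}$ is low. At the marked point of a low cube $F\le v-3N$, so $\Omega$ contains a half-ball of radius $s$ centered there. These half-balls have bounded overlap. Hence there are at most $C\,{\rm vol}(\Omega)/s^n$ low cubes. Explore all cubes that can be reached from a cube containing $x'$ by chains of touching low cubes. Let $x''$ be the best among $x'$ and their marked points. Then $F\ge F(x'')-2N$ on all these cubes.

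Third, make descent steps from $x''$. The path stays in $\{F\le v-5N\}$, and hence in the explored cubes. So it reaches a point with $\norm{\nabla F}\le1$ after $O(N)$ steps. The expected total number of queries is $O(N+T^nN^{-1-n/(1+\nu)})=O(T^\pi)$, which proves (i).

To verify (ii), start at $0$ and apply (i) successively with $\Delta=2^{-i}$ and $\delta=M2^{-(i+1)q}$ for $i=0,1,\ldots$. At any time, output the last point returned. By the KL inequality, run $i$ ends with $f-f(\ox)\le2^{-i-1}$. Its expected cost is $O(2^{i\pi\kappa/\nu})$. By the Markov inequality and the Borel--Cantelli lemma, almost surely its cost is at most $2^{i\pi'\kappa/\nu}$ for all large $i$. Summing these costs gives the claimed rate.
\end{proof}

\section{Conclusions and Further Research}\label{sec:conc}

The IRG methods converge on all ${\cal C}^1$-smooth KL functions exactly when $\theta\le\mu$, and they need neither manually controlled errors nor Lipschitz gradients to admit convergence rates. For $\nu$-H\"older gradients, no first-order method improves their sublinear rates in any fixed dimension $n\ge5+3/\nu$, while a randomized method improves the rate of function values when $n<2+2/\nu$.

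Two questions are not settled here. The first is the critical dimension: we have no result on optimality for $2+2/\nu\le n<5+3/\nu$, that is, for $4\le n\le7$ when the gradient is Lipschitz. The answer may differ for deterministic and randomized methods. Second, the bounds \eqref{lower} are proved along a sparse subsequence. This rules out any faster rate, but it does not show that one function keeps $f(x^k)-f(\ox)\ge ck^{-\nu/\kappa}$ for all large $k$.

\end{document}
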